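\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\tsp}{\operatorname{tsp}}
\newcommand{\mst}{\operatorname{mst}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\title{Approximating Metric TSP by Ears and Matchings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We present a framework for the metric TSP that replaces the Held-Karp relaxation by fractional covers of the vertices with cycles through a root. We show that every instance splits, at negligible cost, into parts on which such a cover can be found in polynomial time at almost the cost of an optimal tour. Sampling cycles from the cover gives both an ear decomposition with a removable pairing and a spanning tree from which edges can be deleted before parity correction.

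The framework yields a randomized polynomial time $1.4999$-approximation algorithm for the TSP on arbitrary metrics, where the best published guarantee was about $3/2-10^{-34}$. The same ratio follows for the traveling salesman path problem.
\end{abstract}

\section{Introduction}

How well the metric traveling salesman problem can be approximated is a central question of combinatorial optimization. The ratio $3/2$ of Christofides~\cite{Chr} and Serdyukov~\cite{Ser} stood for more than forty years, until Karlin, Klein and Oveis Gharan~\cite{KKO} lowered it by $10^{-36}$. Gurvits, Klein and Leake~\cite{GKL} raised the improvement to about $10^{-34}$. Both results study random spanning trees on the near-minimum cuts of a solution to the Held-Karp relaxation. The integrality gap of that relaxation is conjectured to be $4/3$, and ratios below $123/122$ are NP-hard to achieve~\cite{KLS}.

Much larger improvements are known for graphic metrics. After the first step below $3/2$ by Oveis Gharan, Saberi and Singh~\cite{OSS}, M\"omke and Svensson~\cite{MS} reached $1.461$ by letting the parity correction remove edges as well as add them. The ratio was then improved to $13/9$ by Mucha~\cite{Muc}, to $7/5$ by Seb\H{o} and Vygen~\cite{SV}, and recently to $89/64$ by Gupta, Sohrabi and Tun\c{c}el~\cite{GST}. M\"omke and Svensson asked whether their removable pairings can also be used to beat Christofides' algorithm on general metrics. One obstacle is that cheap edges form clusters, nested on many scales, and two expensive edges at a cluster need not share a vertex.

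\paragraph{Our Results and Overview of Techniques.}
We use removable pairings on general metrics as one ingredient of the following result.

\begin{theorem}\label{thm:main}
There is a randomized polynomial time algorithm for the metric TSP whose tour has expected cost at most $1.4999$ times the optimum.
\end{theorem}

The guarantee is with respect to the optimal tour, so it gives no new bound on the Held-Karp relaxation. It is still far from $4/3$, and the degree of the polynomial is very large.

Our relaxation puts weights on cycles through a root so that each vertex is covered with weight one. In Section~\ref{sec:framework} we show that rounding such covers suffices for approximating the TSP. We split off dense regions, as in the approximation scheme of Bartal, Gottlieb and Krauthgamer for doubling metrics~\cite{BGK}. A general metric has no doubling property that would make the boundaries of these regions cheap. We show instead that they are cheap on average over the scales.

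The advantage of a cycle cover is that one cycle traverses a tight cluster on all its scales at once. Nested clusters can therefore be treated as single \emph{atoms}. We order the cycles by exponential clocks (compare~\cite{BGRS,BNS}) and let each atom be claimed by the first cycle that meets it. This one experiment gives two tours.

In Section~\ref{sec:ears} the claimed parts of the cycles serve as ears. An ordering in the style of an $st$-numbering~\cite{ET} turns them into a removable pairing. The resulting tour is good unless neighboring atoms are often claimed by different cycles. In that case an atom is often claimed later than most of its neighbors. If such an atom has odd degree, the parity correction is likely to connect it to an earlier atom, and we can save a tree edge (Section~\ref{sec:algorithms}). Deleting tree edges and reconnecting only when necessary is an idea of Seb\H{o} and van Zuylen~\cite{SvZ}, and a related reconnection step is used in~\cite{GST}. The better of these two tours and Christofides' tour gives Theorem~\ref{thm:main}.

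The result carries over to paths with prescribed ends, as we show in Section~\ref{sec:path}.

\begin{theorem}\label{thm:path}
There is a randomized polynomial time algorithm for the metric traveling salesman path problem that, with high probability, has performance guarantee $1.4999$.
\end{theorem}

\section{Preliminaries}\label{sec:prelim}

\paragraph{Tours and Joins.}
A \emph{tour} of a graph with edge costs $c$ is a connected spanning multigraph on its edges in which all degrees are even. In a metric it can be shortcut to a Hamiltonian cycle. We write $\tsp(G)$ and $\mst(G)$ for the minimum costs of a tour and of a spanning tree, and $t^+=\max\{t,0\}$.

A \emph{$T$-join} is an edge set whose odd-degree vertices are exactly $T$. For $|T|$ even we use two results of Edmonds and Johnson~\cite{EJ} (see~\cite[Chapter 29]{Sch}).
\begin{itemize}
\item[(J1)] Every $y\ge0$ with $y(\delta(S))\ge1$ for all cuts dominates a convex combination of $T$-joins.
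\item[(J2)] A vector $y\in[0,1]^E$ is a convex combination of $T$-joins if $y(\delta(S)\setminus F)-y(F)\ge1-|F|$ for all $S$ and $F\subseteq\delta(S)$ with $|S\cap T|+|F|$ odd.
\end{itemize}
The convex combinations can be computed in polynomial time~\cite{GLS}.

\paragraph{Removable Pairings.}
We need the theorem of~\cite{MS} in the following weighted form.

\begin{lemma}\label{lem:ms}
Let $H$ be a $2$-edge-connected multigraph and let $R$ be a set of its edges, called removable. Suppose that some removable edges form disjoint pairs, that the edges of each pair meet in a vertex of degree three, and that $H$ stays connected when any subset of $R$ with at most one edge per pair is deleted. Then a tour of cost at most $\frac43c(H)-\frac23c(R)$ can be found in polynomial time.
\end{lemma}
\begin{proof}
Let $T$ be the set of odd-degree vertices. For $y\equiv1/3$ the inequality in (J2) reads $|\delta(S)|+|F|\ge3$. It holds because the left side is odd and cuts have at least two edges. So there is a random $T$-join $J$ containing each edge with probability $1/3$. At a vertex of degree three, $J$ has odd degree with mean one, and hence degree one. Deleting $J\cap R$ and doubling $J\setminus R$ thus gives a tour. Its expected cost is the stated bound, and we take the best join in the combination.
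\end{proof}

\section{Approximation Framework}\label{sec:framework}

\begin{definition}[Fractional cycle cover]
Let $(V,c)$ be a finite metric with a root $0$. A \emph{fractional cycle cover} is a list of simple directed cycles $P$ through $0$ (cycles on two vertices are allowed) with weights $\mu_P>0$ such that
\begin{itemize}
\item each $v\ne0$ lies on cycles of total weight exactly one;
\item each cycle has the same weight as its reverse.
\end{itemize}
Its cost is $C=\sum_P\mu_Pc(P)$.
\end{definition}

\begin{theorem}\label{thm:framework}
Let $\alpha\ge1$. Suppose that any fractional cycle cover of cost $C$ can be turned, in polynomial time, into a tour of expected cost at most $\alpha C$. Then for every fixed $\eps>0$ the metric TSP has a polynomial time algorithm with expected ratio $\alpha+\eps$.
\end{theorem}

We first describe a decomposition of the instance and then prove the theorem. Fix $0<\eps\le1/2$. In this section, constants may depend on $\eps$, and $B(v,\rho)$ is the closed ball of radius $\rho$.

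Keep only a maximal set of points whose pairwise distances exceed $\eps/n$ times the diameter. The other points can be inserted at the end for at most $\eps$ times the optimum. After scaling, all distances lie in $[1,n/\eps]$.

Let $N_i=V$ for $i\le0$. For $i\ge1$ let $N_i$ be a maximal subset of $N_{i-1}$ with pairwise distances at least $2^i$. Each point of $N_{i-1}\setminus N_i$ gets a \emph{parent} in $N_i$ at distance less than $2^i$. Following parents from $v$ until we reach $N_i$ gives the \emph{ancestor} $v^{(i)}$, along a path of length less than $2^{i+1}$.

Let $\lambda\ge4+16/\eps$ be a power of two. For $i\ge0$, an \emph{edge of level $i$} joins two points of $N_i$ at distance at most $\lambda2^i$. These edges form a graph $G$, the usual net spanner~\cite{GGN}. It has $O(\log n)$ levels and contains all parent edges.

To bound its stretch, take points $u,v$ and the least $i\ge0$ with $c(u^{(i)},v^{(i)})\le\lambda2^i$. If $i>0$, then $c(u,v)>(\lambda-4)2^{i-1}$. The path through $u^{(i)}$ and $v^{(i)}$ then has length at most $c(u,v)+8\cdot2^i\le(1+\eps)c(u,v)$. Hence $\tsp(G)$ is at most $1+\eps$ times the optimum.

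We fix the constants
\[
M=2^b\ge6336\lambda^2/\eps,\qquad q=M^2,\qquad
\Lambda=\lceil528\lambda M(b+4+\log_2\lambda)/\eps\rceil,
\]
where $b$ is an integer. For an offset $s\in\{0,\dots,\Lambda-1\}$ we run stages $j=s,s+\Lambda,\dots$, ending with the first $j$ for which $2^j\ge6n/\eps$. The stages shrink a set $U$ of \emph{active} points, initially $V$. Stage $j$ has scale $R=2^j$ and works as follows.
\begin{enumerate}
\item Call $v\in U$ \emph{dense} if $|U\cap N_i\cap B(v,R)|>qR/2^i$ for some $0\le i\le j$. Choose a maximal set $D$ of dense points with pairwise distances greater than $3R$. If $D=\emptyset$, the stage does nothing. Otherwise let $\phi(v)=c(v,D)$.
\item For $\theta\in[4R,5R]$ let $Y=\{v\in U:\phi(v)\le\theta\}$. Let $\partial$ be the set of points of $U\setminus Y$ that have an edge of level less than $j$ to $Y$. Let $S$ consist of $Y\cap N_j$ and all points $v^{(i)}$ with $v\in\partial$ and $0\le i\le j$.
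\item Let $Z$ consist of the parent edges on the paths from each $v\in\partial$ to $v^{(j)}$, together with a maximal forest of level-$j$ edges on $\{v\in N_j:\phi(v)\le2\lambda R\}$. Choose $\theta$ to minimize $c(Z)$.
\item Put $X=Y\setminus S$. The new active set is $U'=U\setminus X$. The \emph{part} $G_X$ is obtained from $G[U]$ by contracting $U'$ to a root.
\end{enumerate}

\begin{lemma}\label{lem:stage}
Every stage has the following properties.
\begin{itemize}
\item[(a)] $U'$ contains $N_j$ and is closed under taking parents.
\item[(b)] For $0\le i\le j$, each ball of radius $R/3$ contains at most $qR/2^i$ points of $U'\cap N_i$.
\item[(c)] $\tsp(G[U'])+\tsp(G_X)\le\tsp(G[U])+2c(Z)$ and $\mst(G[U'])+\mst(G_X)\le\mst(G[U])+c(Z)$.
\item[(d)] Tours of $G[U']$ and $G_X$ can be combined into a tour of $G[U]$ at extra cost at most $c(Z)$.
\end{itemize}
\end{lemma}
\begin{proof}
By induction, $U$ contains $N_j$ and is closed under parents. No point of $N_j$ is deleted. If $v\in U'$ had its parent in $X$, then $v\notin N_j$, and $v$ would be in $\partial$ or be an ancestor of a point of $\partial$. Its parent would then be in $S$, a contradiction. This proves (a).

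Dense points have $\phi\le3R$, while $\phi(v^{(i)})>3R$ for $v\in\partial$ and $i<j$. So all dense points of $U'$ are in $N_j$. A ball of radius $R/3$ that contains a non-dense active point $v$ lies in $B(v,R)$. Any other such ball contains at most one point of $U'$. This proves (b).

An edge $uv$ of $G[U]$ with an end in $X$ has level less than $j$. Therefore $c(u^{(j)},v^{(j)})\le\lambda R/2+4R\le\lambda R$, and both ancestors have $\phi\le2\lambda R$. They are thus connected in $Z$. Every neighbor of $X$ in $U'$ lies in $S$ and is connected in $Z$ to its ancestor in $N_j$. Hence, for each component $K$ of $G[X]$, all neighbors of $K$ in $U'$ and all ancestors $v^{(j)}$ with $v\in K$ lie in one component of $(U',Z)$.

Given a tour or spanning tree of $G[U]$, its edges incident to $X$ form a tour or a connected spanning subgraph of $G_X$. Its other edges, together with $Z$, connect $U'$. A tour of $G[U]$ or of $G_X$ has an even number of edges leaving each $K$. So the parity defects in both (c) and (d) can be corrected by a join inside $Z$.
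\end{proof}

It remains to show that the sets $Z$ are cheap. View the complete graph on $V$ as a continuous space in which edges are segments. Let $f(\rho)$ be the infimum length of a connected finite union of subsegments that comes within distance $\rho$ of every point of $V$. The function $f$ is nonincreasing, and $f(0)\le\mst(G)$. The next lemma, proved in Appendix~\ref{app:prune}, says that $f$ drops wherever the number of net points grows faster than linearly in the radius.

\begin{lemma}\label{lem:prune}
Let $\emptyset\ne D\subseteq V$. If the points of $P\subseteq V$ have pairwise distances at least $d>0$ and are all within distance $\rho$ of $D$, then
\[
d\,|P|\le8(\rho+d)|D|+4\big(f(d/4)-f(\rho+d)\big).
\]
\end{lemma}

\begin{lemma}\label{lem:cheap}
For some offset $s$, the sets $Z$ of all stages have total cost at most $2\eps\mst(G)$.
\end{lemma}
\begin{proof}
Consider a stage with $D\neq\emptyset$. Let $n_i$ be the number of points of $N_i$ with $\phi\le2\lambda R$, and let $f_j=f(R/(4M))-f(4\lambda R)$. By Lemma~\ref{lem:prune},
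\begin{equation}\label{eq:ni}
2^in_i\le24\lambda R|D|+4f_j\qquad\text{for }j-b\le i\le j.
\end{equation}

\begin{claim}\label{cl:up}
$c(Z)\le\frac\eps4qR|D|+264\lambda Mf_j$.
\end{claim}
\begin{proof}[Proof of Claim]
Pick $\theta$ uniformly at random. Suppose that $u\in N_i\setminus N_{i+1}$ lies on the path from some $v\in\partial$ to $v^{(j)}$, with $i<j$. The edge from $v$ to $Y$ has level at most $i$, so $|\phi(u)-\theta|\le2\lambda2^i$. The parent edge of $u$ costs less than $2^{i+1}$.

If $i\le j-b$, then $3R<\phi(u)\le6R$ and $u$ is not dense. Group the non-dense active points of $N_i$ with $\phi\le6R$ by their ancestors in $N_{j-2}$. There are at most $n_{j-2}$ groups. Each has diameter at most $R$, and hence at most $qR/2^i$ members. A given member is used with probability at most $4\lambda2^i/R$. Summing over $i\le j-b$ gives expected cost at most $16\lambda q(R/M)n_{j-2}$.

The parent edges with $i>j-b$ cost at most $Rn_{j-b}$, and the forest on $N_j$ costs at most $\lambda Rn_{j-b}$. By~\eqref{eq:ni} the expected total is at most $66\lambda M(24\lambda R|D|+4f_j)$. The claim follows from the choice of $M$.
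\end{proof}

\begin{claim}\label{cl:down}
$qR|D|/2\le\mst(G_X)+c(Z)$.
\end{claim}
\begin{proof}[Proof of Claim]
View a minimum spanning tree of $G_X$ as a set of edges of $G$, and add $Z$. By the proof of Lemma~\ref{lem:stage}, this set connects each $u\in Y$ to $u^{(j)}$. For $v\in D$, the ancestors in $N_j$ of the points of $B(v,R)$ are within $6R\le\lambda R$ of each other, so they are connected in $Z$. Thus, for some $i\le j$, more than $qR/2^i$ points of $N_i\cap B(v,R)$ lie in one component. This component has length at least $2^{i-1}$ in the open ball of radius $2^{i-1}$ around each of them. These balls are disjoint, also for different $v\in D$.
\end{proof}

The two claims and Lemma~\ref{lem:stage}(c) give
\[
c(Z)\le\eps\big(\mst(G[U])-\mst(G[U'])\big)+528\lambda Mf_j .
\]
The first term telescopes over the stages. The sum of $f_j$ over all integers $j$ is at most $(b+4+\log_2\lambda)f(0)$. For some offset, the second terms therefore add up to at most $\eps\mst(G)$.
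\end{proof}

Property (b) makes the active set simple on small scales. The following consequence is proved in Appendix~\ref{app:tw}.

\begin{lemma}\label{lem:tw}
Let $U$ be the active set after a stage of scale $R'$, or let $U=V$ and $R'=2^{s-\Lambda}$. If $W\subseteq U$ is covered by a constant number of balls of radius $R'/6$ centered at points of $V$, then $G[W]$ has treewidth $O(\log n)$.
\end{lemma}

In a graph of treewidth $t$ with a root and with prizes on the vertices, a closed walk from the root that maximizes the collected prize minus the cost can be found in time $2^{O(t)}n^{O(1)}$. We use the standard dynamic program on a tree decomposition of width $O(t)$, computed as in~\cite{RS}, with the root in every bag. Each edge is taken at most twice. A state records which bag vertices are unused, even or odd, and how the used ones are partitioned into components. Bodlaender, Cygan, Kratsch and Nederlof~\cite{BCKN} show that a weighted family of partitions of a $k$-set can be reduced to $2^{k-1}$ members while preserving the best connected completion of every partition. The time per member is $2^{O(k)}$, which gives the stated bound.

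\begin{proof}[Proof of Theorem~\ref{thm:framework}]
Run the stages with the offset that minimizes the total cost of the sets $Z$. The last active set lies in one ball of radius $R/6$. By Lemma~\ref{lem:tw} we can find an optimal tour of it.

Now consider a part $G_X$ of scale $R$. Each of its vertices has a path of parent edges to the root of length at most $2R$. Split an optimal tour of $G_X$ at its visits to the root. Cut the resulting walks again whenever they have run for length at least $4R/\eps$ since the last cut, and join both new ends to the root along parent edges. This gives closed walks through the root of total cost at most $(1+\eps)\tsp(G_X)$.

The non-root vertices of each such walk lie on a walk in $G$ of length at most $(4/\eps+\lambda+4)R$. They are therefore covered by a constant number $k$ of balls of radius $2^{-\Lambda}R/6$ centered at points of $V$. Call the intersection of $X$ with $k$ such balls a \emph{window}. There are at most $n^k$ windows, and by Lemma~\ref{lem:tw} each of them, together with the root, has treewidth $O(\log n)$.

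Consider the linear program that weights closed walks from the root, each staying inside some window, so as to cover every vertex of $X$ with weight at least one at minimum cost. Its value is at most $(1+\eps)\tsp(G_X)$. The separation problem for its dual is the prize-collecting problem above, solved once per window. So we obtain an optimal solution in polynomial time~\cite{GLS}. Shortcut it until all walks are simple cycles and all vertices are covered with weight exactly one, and split each weight evenly between the two directions. The result is a fractional cycle cover in the shortest path metric of $G_X$.

We round the cover of each part and combine the tours by Lemma~\ref{lem:stage}(d). By Lemmas~\ref{lem:stage}(c) and~\ref{lem:cheap}, the expected cost is at most $\big(\alpha(1+\eps)(1+4\eps)+2\eps\big)\tsp(G)$. Rescaling $\eps$ completes the proof.
\end{proof}

\section{Finding a Removable Pairing by Sampling Cycles}\label{sec:ears}

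From now on we fix a metric $(V,c)$ with root $0$ and a fractional cycle cover $\mu$ of cost $C$. The notation of Section~\ref{sec:framework} is no longer needed.

Let $x_{uv}=x_{vu}$ be the weight of the cycles that use the arc $(u,v)$. Write $x(A,B)$ for the total weight of the arcs from $A$ to $B$, and $m_S=x(V\setminus S,S)$. Then $m_S\ge1$ for every nonempty $S\not\ni0$. As a vector on undirected edges, $x$ has cost $C/2$ and satisfies (J1). As in Wolsey's analysis~\cite{Wol}, Christofides' algorithm therefore returns a tour of cost at most
\begin{equation}\label{eq:chr}
\tfrac32C-\Delta,\qquad\text{where }\Delta=C-\mst(V).
\end{equation}

\subsection{Atoms}

Let $\eta=0.008$. A \emph{$t$-cluster} is a component of the graph of all edges of cost at most $t$. The \emph{atoms} are the inclusion-wise maximal sets $A$ that are $t$-clusters for some $t\ge0$, avoid the root, and have $m_A\le1+\eta$. Clusters form a laminar family and singletons qualify, so the atoms partition $V\setminus\{0\}$. We regard $\{0\}$ as an additional atom, but sums over $A$ will exclude it.

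Let $a_A$ be the minimum cost of an edge leaving $A$, and put $a_{\{0\}}=0$. Let $r_A=\sum_{u,v\in A}x_{uv}c(u,v)$. An arc $(u,v)$ that enters an atom $B$ has \emph{excess} $c(u,v)-a_B\ge0$. If $\Gamma$ is the $x$-weighted sum of all excesses, then
\begin{equation}\label{eq:C}
C=\sum_A(r_A+m_Aa_A)+\Gamma.
\end{equation}

\begin{lemma}\label{lem:atoms}
We have $\Gamma\le126\Delta$. Moreover, if $k_t$ is the number of $t$-clusters inside a non-root atom $A$, then $\int_0^{a_A}k_t\,dt\le r_A+m_Aa_A$.
\end{lemma}
\begin{proof}
For a $t$-cluster $S$ let $x_t(S)\ge m_S$ be the weight of the arcs of cost greater than $t$ with head in $S$. If $S_0$ denotes the $t$-cluster of the root, then
\[
\Delta=\int_0^\infty\Big(x_t(S_0)+\sum_{S\ne S_0}(x_t(S)-1)\Big)\,dt,
\]
and all terms are nonnegative. An arc $(u,v)$ entering $B$ contributes to $\Gamma$ for $a_B\le t<c(u,v)$. For such $t$, the maximality of atoms implies that the $t$-cluster $S$ of $v$ is $S_0$ or has $m_S>1+\eta$. In the latter case $x_t(S)\le(1+1/\eta)(x_t(S)-1)$. Since $1+1/\eta=126$, the first statement follows.

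For $t<a_A$, each $t$-cluster $S\subseteq A$ has $x_t(S)\ge1$. So $k_t$ is at most $m_A$ plus the weight of the arcs inside $A$ of cost greater than $t$. Integrating gives the second statement.
\end{proof}

A \emph{visit} to $A$ is a maximal subpath of a cycle inside $A$, and it has the weight of that cycle. The visits have total weight $m_A$. Let $\mu_A$ be the weight of the cycles that meet $A$, and let $e_A=m_A-\mu_A$. Then $1\le\mu_A\le m_A\le1+\eta$. The visits that are not the first of their cycle to $A$ have weight $e_A$, and so do those that are not the last. All visits of cycles that visit $A$ more than once have weight at most $2e_A$.

\subsection{Sampling}

Give each cycle $P$ an independent exponential time of rate $\mu_P$. Only the order of these times will be used by the algorithms. The first cycle that meets $A$ \emph{claims} $A$. We denote its time by $\tau_A$ and put $\tau_{\{0\}}=0$. The claiming cycle is $P$ with probability $\mu_P/\mu_A$. This choice is independent of $\tau_A$ and of the times of the cycles that avoid $A$.

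For distinct non-root atoms $A,B$, let $\sigma_{AB}$ be the weight of the cycles that meet $B$ but not $A$. Define
\[
s_{AB}=\Pr[\tau_B<\tau_A]=\frac{\sigma_{AB}}{\mu_A+\sigma_{AB}}\le0.502 .
\]
For the root $B$ we put $s_{AB}=0$. Each visit to $A$ has two neighboring atoms, the one before it and the one after it, and so two values $s_{AB}$. Let
\[
\ell_A=\sum_{B\ne A}x(A,B)s_{AB},
\]
and let $u_A$ be the weighted sum, over all visits to $A$, of the smaller of the two values. The weighted sum of the larger values is then $2\ell_A-u_A$. In particular,
\begin{equation}\label{eq:lu}
u_A\le\ell_A\qquad\text{and}\qquad2\ell_A-u_A\le0.502\,m_A\le0.5061 .
\end{equation}

\begin{lemma}\label{lem:ears}
We can find in polynomial time a tour of expected cost at most
\[
\tfrac32C+0.17\,\Gamma-\tfrac23\sum_A\Big(0.02024\,r_A+(0.2403-0.56\,\ell_A-0.22\,u_A+0.98\,e_A)\,a_A\Big).
\]
\end{lemma}
\begin{proof}
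We build a graph $H$, define a removable pairing on it, and then bound the cost.

\medskip\noindent\emph{The graph.}
Start with the root and process the cycles in order of time. The \emph{ears} of a cycle $Q$ are its maximal subpaths that have at least one inner vertex and whose inner vertices all lie in atoms claimed by $Q$. Their ends lie in atoms claimed earlier or are the root. Add these ears to $H$.

For each atom $A$ claimed by $Q$, take a minimum cost forest spanning $A$ in which each tree contains exactly one vertex of $Q$. Add two copies of this forest to $H$. A visit of $Q$ to $A$, together with the trees attached to it, is called a \emph{cell}. The root is also a cell. Let $I_A$ be the cost of the arcs of $Q$ inside $A$ plus the cost of one copy of the forest.

Put $h_A=1-1/\mu_A\le\eta$. The claiming cycle misses any given cluster inside $A$ with probability at most $h_A$. The cost of the forest is the integral over $t<a_A$ of the number of missed $t$-clusters. By Lemma~\ref{lem:atoms} its expectation is at most $h_A(r_A+m_Aa_A)$. Hence
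\begin{equation}\label{eq:I}
\E[I_A]\le r_A/\mu_A+h_A(r_A+m_Aa_A)=r_A+h_Am_Aa_A .
\end{equation}

\medskip\noindent\emph{The pairing.}
We maintain a linear order in which each cell $K$ is represented by two points $K^-<K^+$. The intervals $[K^-,K^+]$ will be nested or disjoint, and the interval of the root contains all others. A new ear with ends in cells $K$ and $K'$ is directed as follows:
\begin{itemize}
\item from $K^+$ to $K'^-$ if the interval of $K$ lies below that of $K'$;
\item from $K^-$ to $K'^-$ if the interval of $K'$ lies strictly inside that of $K$;
\item from $K^-$ to $K^+$ if $K=K'$.
\end{itemize}
The cells of the ear are inserted in order, as consecutive intervals, just above its starting point. Thus every ear runs upward. When all ears have been added, we reverse the order and all ears with probability $1/2$. After this, the lower point of a cell is its \emph{entry point}, and the edge by which its own ear enters it is its \emph{entry edge}.

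Declare removable the last edge of every ear and one copy of every forest edge. Next consider each atom $A$ with $I_A<a_A$ for which some ear ends at the entry point of a cell $K\subseteq A$, and choose one such ear. Let $(v,w)$ be the entry edge of $K$, and let $(v',w')$ be the last edge of the chosen ear. Subdivide $(v,w)$ by a new vertex $z$ at distance zero from $w$, and replace $(v',w')$ by $(v',z)$. The edges $(v,z)$ and $(v',z)$ are removable and form a pair.

The modified graph still arises from the root by adding ears and pairs of parallel edges, so it is $2$-edge-connected. Each new vertex has degree three. Suppose that we delete removable edges, at most one per pair. Every cell stays connected, and every non-root cell keeps a connection to a cell with a lower entry point. So the graph stays connected, and Lemma~\ref{lem:ms} applies. Contracting the edges $(z,w)$ turns its output into a tour of $V$.

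\medskip\noindent\emph{The cost.}
In Lemma~\ref{lem:ms} a removable edge has factor $2/3$ and any other edge has factor $4/3$. Ignore the pairs for the moment. A forest edge has total factor $2$. Each of the two end edges of an ear is removable with probability $1/2$. Since $\mu$ is invariant under reversal, the first arcs and the last arcs of ears, in the direction of their cycles, have the same expected cost. We may therefore charge $4/3$ to each arc of a cycle whose head lies in an atom it claims, and $2/3$ to each arc from such an atom to an atom with smaller time.

An arc of the second kind from $A$ to a non-root atom costs $a_A$ plus the excess of its reverse. An arc to the root costs its own excess. So every excess is charged with factor at most $\frac43+\frac23\cdot0.502<1.67$. Apart from excesses, the expected charge of $A$, including its forest, is at most
\begin{equation}\label{eq:charge}
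\Big(\frac{4}{3\mu_A}+2h_A\Big)(r_A+m_Aa_A)+\tfrac23\ell_Aa_A
=\big(\tfrac43+\tfrac23h_A\big)(r_A+m_Aa_A)+\tfrac23\ell_Aa_A .
\end{equation}

A pair at $A$ makes an edge of cost at least $a_A$ removable, and it lengthens another removable edge by at most $I_A$. It thus saves at least $\frac23(a_A-I_A)$. To see how often this happens, consider the cycles $P$ that visit $A$ exactly once. Let $B(P)$ be a neighbor of that visit with the larger value $s_{AB}$. Let $\kappa$ be the weight of those $P$ with $\tau_{B(P)}>\tau_A$. Both $\kappa$ and $I_A$ are determined by the cycles up to and including time $\tau_A$.

\begin{claim}
Given the cycles up to time $\tau_A$, the probability that some ear ends at the entry point of a cell of $A$ is at least $0.22\,\kappa$.
\end{claim}
\begin{proof}[Proof of Claim]
Let $P$ be a cycle counted in $\kappa$. Consider the event that $P$ is the first cycle after time $\tau_A$ that meets $A$ or $B(P)$. It has probability at least $\mu_P/(2+2\eta)$, and these events are disjoint for different $P$.

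In this event $P$ claims $B(P)$ and has an ear with exactly one end in $A$, say in the cell $K$. No earlier ear has an end in $A$, so the interval of $K$ contains no other cell. The ear therefore ends at $K^-$ or starts at $K^+$. In one of the two orientations it ends at the entry point of $K$. Finally, $1/(4+4\eta)\ge0.22$.
\end{proof}

As $\kappa\le1+\eta$, the expected saving at $A$ is at least $\frac23\big(0.22\,a_A\E[\kappa]-0.22176\,\E[I_A]\big)$. For a non-root atom $B$ we have
\[
\Pr[\tau_B>\tau_A]=\frac{\mu_A+\sigma_{AB}-\mu_B}{\mu_A+\sigma_{AB}}\ge s_{AB}-\eta,
\]
and the inequality is trivial for the root. Hence $\E[\kappa]\ge2\ell_A-u_A-1.004\,e_A-\eta(1+\eta)$.

Together with~\eqref{eq:I} and~\eqref{eq:charge}, this shows that the net charge of $A$ is at most $\frac32(r_A+m_Aa_A)$ minus $\frac23$ times
\[
\big(\tfrac14-h_A-0.22176\big)r_A+\big(\tfrac14m_A-1.22176\,h_Am_A-\ell_A+0.22\,\E[\kappa]\big)a_A .
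\]
The coefficient of $r_A$ is at least $0.02024$. For the coefficient of $a_A$ we use $m_A=\mu_A+e_A$, $h_Am_A\le1.008(\mu_A-1)$ and $\mu_A-1\le\eta-e_A$. It is at least
\[
\tfrac14-0.56\,\ell_A-0.22\,u_A-0.982(\mu_A-1)-0.0018\ \ge\ 0.2403-0.56\,\ell_A-0.22\,u_A+0.98\,e_A .
\]
The lemma now follows from~\eqref{eq:C}.
\end{proof}

\section{An Improved Approximation Algorithm}\label{sec:algorithms}

Lemma~\ref{lem:ears} improves on $\frac32C$ when $\Gamma$ and the values $\ell_A$ are small. We now give an algorithm that profits from large $\ell_A$, and then combine the bounds.

\subsection{Deleting Tree Edges}

Use the same random times. Order the atoms by $\tau_A$, with the root first, and order atoms claimed by the same cycle by their first visits. The \emph{parent arc} of $A$ is the arc by which its claiming cycle first enters $A$. It comes from an earlier atom, the \emph{parent} of $A$. This defines a tree $\mathcal T$ on the atoms.

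Let $F_0$ consist of the parent arcs and a minimum spanning tree of each atom. By Lemma~\ref{lem:atoms}, the tree inside $A$ costs at most $r_A+(m_A-1)a_A$. The parent arc of $A$ costs $a_A$ plus its excess, and it equals $(u,v)$ with probability at most $x_{uv}$. Hence $\E[c(F_0)]\le C$ by~\eqref{eq:C}.

For an atom $A$ with parent $B$, let $\rho_A$ be the weight of the arcs from $A$ to the other atoms that are not earlier than $B$. Give the edge $AB$ of $\mathcal T$ the weight
\[
\omega_A=(1-2\rho_A)^+\min\{a_A,a_B\}.
\]

\begin{lemma}\label{lem:delete}
Given a matching $\mathcal M$ in $\mathcal T$, we can find in polynomial time a tour of expected cost at most $c(F_0)+C/2-\omega(\mathcal M)$.
\end{lemma}
\begin{proof}
Discard the edges of weight zero, so that $\mathcal M$ avoids the root. Process the edges $AB$ of $\mathcal M$, where $B$ is the parent, from the latest $A$ to the earliest. If $A$ has an odd number of remaining arcs to children, delete the parent arc of $A$ and put $L=A$. Otherwise delete the parent arc of $B$ and put $L=B$. Later steps do not affect the arcs leaving or entering $A$. So in the final forest $F$, an odd number of edges leave $A$, and $L$ is the earliest atom in the component of $A$.

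By (J1), sample a join $J$ for the odd-degree vertices of $F$ that contains each edge $uv$ with probability at most $x_{uv}$. It must contain an edge leaving $A$. With probability at least $1-\rho_A$, all such edges go to atoms earlier than $B$, and hence earlier than $L$. If this fails, we add two copies of the deleted arc.

Every component of $F$ other than that of the root is now joined to an atom earlier than all of its own. All degrees are even, so we have a tour. The deleted arc costs at least $\min\{a_A,a_B\}$, and in expectation we save at least a fraction $1-2\rho_A$ of it.
\end{proof}

To bound the maximum weight of a matching we need three more quantities. Call an atom $B\ne A$ \emph{old} for $A$ if it is not the root and $\tau_B<\tau_A$. Let $b_A$ be the weight of the arcs from $A$ to the other atoms that are not old for $A$. Define
\[
\zeta_A=\E\big[(\tfrac12-b_A)^+\big],\qquad
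\xi_A=\max\Big\{\tfrac14,\ \max_{B\ne A,\{0\}}x(A,B)\Big\},\qquad
g_A=1-2\xi_A .
\]

\begin{lemma}\label{lem:tree}
We can find in polynomial time a tour of expected cost at most
\[
\tfrac32C-0.219\sum_A(g_A-2\eta)^+\min\{(1-g_A)\zeta_A,\,0.024\}\,a_A
+0.219\cdot0.048\Big(\Gamma+\sum_Ae_Aa_A\Big).
\]
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:delete} to a maximum weight matching. Let $j_A$ be the number of children of the parent of $A$ that are later than $A$. Give the edge from $A$ to its parent the value $(3-j_A)^+/9$. The values at any atom add up to at most $(3+3+2+1)/9=1$. As $\mathcal T$ is bipartite, the maximum weight is at least $\sum_A\omega_A(3-j_A)^+/9$.

Fix $A$ with $g_A>2\eta$, and drop the index from $a,b,g,\xi,\zeta$. Condition on $\tau_A$ and on the times of the cycles that avoid $A$. This determines the old atoms, their order, and $b$. Put $z=(\frac12-b)^+$ and $\gamma=4\xi z$, so that $\gamma\le\min\{2z,2\xi\}$.

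List the old neighbors of $A$ from the latest to the earliest as $B_1,B_2,\dots$, and let $S_i=\sum_{k\le i}x(A,B_k)$. Define $y(B_i)=\min\{\gamma,2(z-S_i)^+\}$, and let $y(B)=\gamma$ if $B$ is not old. If the parent is $B_i$, then $\rho_A\le b+S_i$. If the parent is neither old nor the root, then $\rho_A\le b$. Since $a_{\{0\}}=0$, in all cases the parent $B$ satisfies
\[
\omega_A\ge y(B)\min\{a,a_B\}.
\]

\begin{claim}\label{cl:value}
$\sum_{B\ne A}x(A,B)\,y(B)\ge\gamma g/2$.
\end{claim}
\begin{proof}[Proof of Claim]
We may assume $z>0$. The atoms that are not old contribute $\gamma b$, which suffices if $z\le\xi$. Otherwise let $k$ be the first index with $S_k\ge z-\xi$. It exists because the old neighbors have weight at least $1-b$. For $i<k$ we have $y(B_i)=\gamma$.

Let $p=x(A,B_k)$ and $d=z-\xi-S_{k-1}$, where $S_0=0$. Then $0<d\le p\le\xi$ and $z-S_k=\xi+d-p$. Moreover,
\[
2p(\xi+d-p)=2\xi d+2(p-d)(\xi-p)\ge\gamma d,
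\]
so $p\,y(B_k)\ge\gamma d$. The total is at least $\gamma(b+S_{k-1}+d)=\gamma(\frac12-\xi)$.
\end{proof}

Call an occurrence of an arc from $B$ to $A$ on a cycle \emph{good} if it starts the first visit of that cycle to $A$ and ends its last visit to $B$. Suppose that it is the parent arc and that $B$ is not the root. Then all later children of $B$ are claimed by later cycles. Given the cycles up to time $\tau_A$, an unclaimed atom $A'$ becomes a child of $B$ with probability at most $x(B,A')$. So the conditional expectation of $j_A$ is at most $m_B\le1+\eta$.

A good occurrence on $P$ is the parent arc with probability $\mu_P/\mu_A$, and $(2-\eta)/(9\mu_A)\ge0.219$. Under our conditioning, the expectation of $\omega_A(3-j_A)^+/9$ is therefore at least
\[
0.219\sum_{\text{good occurrences}}\mu_P\,y(B)\min\{a,a_B\}.
\]
Let $L_A$ be the weighted sum, over all occurrences of arcs from another atom $B$ to $A$, of $(a-a_B)^+$, plus $a_B$ if the occurrence does not end a last visit to $B$. The occurrences that do not start a first visit to $A$ have weight $e_A\le\eta$. Since $y\le\gamma$, Claim~\ref{cl:value} shows that the sum over good occurrences is at least $\gamma\,(ga/2-\eta a-L_A)^+$.

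We now remove the conditioning, using $\E[\gamma]=2(1-g)\zeta$. The contribution of $A$ is at least
\[
0.219\,(1-g)\zeta\,\big((g-2\eta)a-2L_A\big)^+
\ \ge\ 0.219\big((g-2\eta)^+\min\{(1-g)\zeta,\,0.024\}\,a-0.048\,L_A\big).
\]
The right side is a valid lower bound also when $g\le2\eta$, as it is then nonpositive. Finally, for an arc from $B$ to $A$, the quantity $(a_A-a_B)^+$ is at most the excess of the reverse arc. Hence $\sum_AL_A\le\Gamma+\sum_Be_Ba_B$.
\end{proof}

\subsection{Combining the Algorithms}

The next lemma shows that every atom gains in Lemma~\ref{lem:ears} or in Lemma~\ref{lem:tree}.

\begin{lemma}\label{lem:local}
Every non-root atom $A$ satisfies
\[
\Phi_A:=0.2403-0.56\,\ell_A-0.22\,u_A+15.33\,(g_A-2\eta)^+\min\{(1-g_A)\zeta_A,\,0.024\}\ \ge\ 0.022 .
\]
\end{lemma}
\begin{proof}
We drop the index $A$ and first relate $\zeta$ to $\ell$ and $g$ to $u$.

\begin{claim}\label{cl:zeta}
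For every $0<\nu\le1$ we have $\zeta\ge\ell\,(\nu-\nu^2/2)/0.502-0.508\,\nu$.
\end{claim}
\begin{proof}[Proof of Claim]
Choose $t$ with $\Pr[\tau_A\ge t]=\nu$. The probability that $\tau_A\ge t$ and $B$ is not old equals $\chi(s_{AB})$, where $\chi(s)=(1-s)\nu^{1/(1-s)}$. This also holds for the root. The function $\chi$ is convex, with $\chi(0)=\nu$ and $\chi(0.502)\le\nu^2/2$. Thus $\chi(s)\le\nu-(\nu-\nu^2/2)s/0.502$ on $[0,0.502]$, and
\[
\zeta\ge\E\big[(\tfrac12-b)\mathbf 1_{\tau_A\ge t}\big]
=\frac\nu2-\sum_{B\neq A}x(A,B)\chi(s_{AB})
\ge\frac{\ell(\nu-\nu^2/2)}{0.502}-\Big(m_A-\frac12\Big)\nu .\qedhere
\]
\end{proof}

\begin{claim}\label{cl:u}
If $g<1/2$, then $g+2\eta\ge0$ and $u\le\psi(g+2\eta)$, where $\psi(t)=t(1.51-0.498t)/(1+t)$.
\end{claim}
\begin{proof}[Proof of Claim]
Let $t=g+2\eta$, and let $B$ be a non-root atom with $x(A,B)=\xi$. We have $\mu_A+\sigma_{AB}\le m_{A\cup B}=m_A+m_B-2\xi$. So $0\le\sigma_{AB}\le t$ and $s_{AB}\le t/(1+t)$.

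The visits to $A$ that have $B$ on both sides have weight at most $e_B\le\eta$. Hence the visits that do not have $B$ as a neighbor have weight at most $m_A-2\xi+\eta\le t$. Therefore $u\le0.502\,t+(1.008-t)\,t/(1+t)=\psi(t)$.
\end{proof}

The function $\psi$ is increasing on $[0,0.516]$. Also $\psi(t)\le0.11+0.7t$ for $t\ge0$, because $0.11-0.7t+1.198t^2>0$. By~\eqref{eq:lu},
\begin{equation}\label{eq:first}
0.2403-0.56\,\ell-0.22\,u\ge0.0985-u/2 .
\end{equation}

If $g\le0.1$, then $u\le\psi(0.116)<0.151$, and~\eqref{eq:first} gives $\Phi\ge0.023$.

Next let $g>0.1$ and $(1-g)\zeta\ge0.024$. Then $\Phi\ge0.0985-u/2+0.3679(g-0.016)$. For $g=1/2$ this is at least $0.023$, since $u\le0.5061$. For $g<1/2$ it is at least $0.03$, since $u\le0.11+0.7(g+0.016)$.

In the remaining case the last term of $\Phi$ is $15.33(g-0.016)(1-g)\zeta$. The factor in front of $\zeta$ is increasing for $g\le1/2$. In each row of the table below we bound this factor from below by $\beta$, bound $u$ by Claim~\ref{cl:u} or~\eqref{eq:lu}, and apply Claim~\ref{cl:zeta} with the given $\nu$.
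\begin{center}
\begin{tabular}{cccccc}
range of $g$ & $u\le$ & $\beta$ & $\nu$ & $\beta\zeta\ge$ & $\Phi\ge$\\\hline
$[0.10,0.18]$ & $0.232$ & $1.158$ & $0.283$ & $0.56\,\ell-0.1665$ & $0.0227$\\
$[0.18,0.24]$ & $0.282$ & $2.06$ & $0.148$ & $0.56\,\ell-0.1549$ & $0.0233$\\
$[0.24,0.50]$ & $\ell$ & $2.6$ & $0.165$ & $0.78\,\ell-0.2180$ & $0.0223$
\end{tabular}
\end{center}
This covers all cases.
\end{proof}

We can now prove the main result.

\medskip\noindent\textbf{Theorem~\ref{thm:main}} (Restated)\textbf{.}
\emph{There is a randomized polynomial time algorithm for the metric TSP whose tour has expected cost at most $1.4999$ times the optimum.}

\begin{proof}
Given a fractional cycle cover, return the cheapest of Christofides' tour and the tours of Lemmas~\ref{lem:ears} and~\ref{lem:tree}. Its expected cost is at most the average of the three bounds with weights $0.6425$, $0.0075$ and $0.35$. Note that $\frac23\cdot0.0075=0.005$ and $0.35\cdot0.219=0.005\cdot15.33$. The average is thus at most $\frac32C$ minus
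\[
0.6425\,\Delta-(0.001275+0.00368)\,\Gamma
+\sum_A\Big(0.0001012\,r_A+0.005\,\Phi_Aa_A+(0.0049-0.00368)\,e_Aa_A\Big).
\]
Let $\delta=1.01\cdot10^{-4}$. By Lemma~\ref{lem:atoms} we have $0.6425\,\Delta\ge0.00509\,\Gamma$, so the terms before the sum are at least $\delta\,\Gamma$. By Lemma~\ref{lem:local} we have $0.005\,\Phi_A\ge0.00011\ge\delta m_A$. By~\eqref{eq:C}, the whole expression is at least $\delta C$.

Fractional cycle covers can therefore be rounded with $\alpha=3/2-\delta=1.499899$. Theorem~\ref{thm:framework} with $\eps=10^{-7}$ gives expected ratio $1.4998991<1.4999$.
\end{proof}

\section{The Traveling Salesman Path Problem}\label{sec:path}

Here the start and the end of the route are prescribed. Zenklusen~\cite{Zen} gave a $3/2$-approximation algorithm for this problem. Traub, Vygen and Zenklusen~\cite{TVZ} proved that, for every $\alpha>1$ and fixed $\eps>0$, it can be approximated within $\alpha+\eps$ in polynomial time using polynomially many calls to an $\alpha$-approximation algorithm for the metric TSP.

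\begin{proof}[Proof of Theorem~\ref{thm:path}]
By Markov's inequality, one run of our algorithm has ratio at most $1.4998995$ with probability bounded below by a positive constant. The best of polynomially many runs fails to achieve this ratio with exponentially small probability. Use this version in the reduction of~\cite{TVZ} with $\eps=10^{-7}$, and take a union bound over the calls.
\end{proof}

\section{Conclusions}

We have reduced the metric TSP, with arbitrarily small loss, to rounding fractional cycle covers, and we have rounded them within a factor below $1.4999$. The rounding combines a removable pairing with the deletion of tree edges. It needs neither maximum entropy trees nor the structure of near-minimum cuts.

By Theorem~\ref{thm:framework}, any better rounding immediately gives a better algorithm for the TSP. We do not know whether fractional cycle covers can be rounded within $4/3$. It also remains open whether our bound can be proved with respect to the Held-Karp relaxation.

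\appendix
\section{Omitted Proofs}

\subsection{Proof of Lemma~\ref{lem:prune}}\label{app:prune}

We may assume $|P|\ge2$. Let $Y$ be a connected set that comes within $d/4$ of every point of $V$, and write $|Y|$ for its length. Let $\rho_1=\rho+d/2$, and let $\Omega$ be the union of the open balls of radius $\rho_1$ around the points of $D$. The open balls of radius $d/2$ around the points of $P$ are disjoint and lie in $\Omega$. The set $Y$ has length at least $d/4$ in each of them, so $|Y\cap\Omega|\ge d|P|/4$.

The closed balls of radius $\rho_1$ around $D$ and the components of $Y\setminus\Omega$ are finitely many closed sets. They cover $Y$ and each of them meets $Y$, so their intersection graph is connected. Take a spanning tree of this graph. Realize a tree edge between two balls by a path of length at most $2\rho_1$ between their centers. Realize a tree edge between a ball and a component by a \emph{spoke} of length $\rho_1$ from the center to the component. Let $Y'$ consist of $D$, the components, and these paths.

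A component of tree degree $k\ge2$ has $k\le2(k-1)$ spokes. The sum of $k-1$ over all components, plus the number of tree edges between balls, equals $|D|-1$. So all added paths, other than the spokes of components of degree one, have total length at most $2\rho_1|D|$.

Each component of degree one forms, with its spoke, a connected set of length at least $\rho_1$ attached at a point of $D$. Cut its cycles open and trim it from its leaves until length $\rho_1$ has been removed. This pays for the spoke and keeps $Y'$ connected. Every removed point is within $\rho_1$ of what remains.

Now $|Y'|\le|Y|-d|P|/4+2\rho_1|D|$, and every point of $Y$ is within $\rho_1$ of $Y'$. Since $d/4+\rho_1\le\rho+d$, we obtain $f(\rho+d)\le f(d/4)-d|P|/4+2(\rho+d)|D|$. \qed

\subsection{Proof of Lemma~\ref{lem:tw}}\label{app:tw}

If $R'/6<1$, then $W$ has constant size, so assume otherwise. Call a set \emph{$d$-separated} if its pairwise distances are at least $d$. We first show that there is a constant $K$ such that, for all $1\le d\le\rho$,
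\begin{equation}\label{eq:growth}
\text{a $d$-separated subset of $W$ in a ball of radius $\rho$ has at most $K\rho/d$ points.}
\end{equation}

Suppose that $\rho\le R'/6$, and consider the first stage whose scale $R''$ is at least $6\rho$. Then $R''\le R'$ and $R''\le6\cdot2^\Lambda\rho$. Put $i=\max\{0,\lfloor\log_2d\rfloor-2\}$, so that $2^i\ge d/8$. The points of the set have distinct ancestors in $N_i$. These are active and lie in a ball of radius $2\rho\le R''/3$. By Lemma~\ref{lem:stage}(b) there are at most $8qR''/d\le48q2^\Lambda\rho/d$ of them. For $\rho>R'/6$, apply this bound to each of the balls that cover $W$, with $\min\{d,R'/6\}$ in place of $d$. This proves~\eqref{eq:growth}.

Let $\gamma=1/(4K)$. We show that for every $W'\subseteq W$ we can delete $O(\log n)$ vertices from $G[W]$ so that each component contains at most $(1-\gamma)|W'|$ points of $W'$. By the standard recursive construction of tree decompositions from balanced separators~\cite{RS}, this gives treewidth $O(\log n)$.

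If $|W'|\le1/\gamma$, delete $W'$. Otherwise choose $v\in W$ and the smallest possible $\rho$ such that $B(v,\rho)$ contains at least $\gamma|W'|$ points of $W'$. Then $\rho\ge1$. By~\eqref{eq:growth}, the set $W\cap B(v,2\rho)$ is covered by at most $2K$ open balls of radius $\rho$ centered in $W$. By the minimality of $\rho$, it contains at most $|W'|/2$ points of $W'$.

Pick $\theta\in[\rho,2\rho]$ uniformly at random, and delete the inner ends of all edges of $G[W]$ that leave $B(v,\theta)$. If $2^i\le2\rho$, then $W\cap N_i$ has at most $2K\rho/2^i$ points in $B(v,2\rho)$. Each of them is the inner end of such an edge of level $i$ with probability at most $\lambda2^i/\rho$. If $2^i>2\rho$, there are at most $K$ candidates. So we delete at most $2K\lambda$ vertices per level in expectation, and $O(\log n)$ in total for some $\theta$. Each remaining component lies inside $B(v,2\rho)$ or outside $B(v,\rho)$, as required. \qed

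\begin{thebibliography}{99}\small

\bibitem{BGK} Y.~Bartal, L.-A.~Gottlieb, and R.~Krauthgamer. The traveling salesman problem: low-dimensionality implies a polynomial time approximation scheme. \emph{SIAM Journal on Computing}, 45, 2016.

\bibitem{BCKN} H.~L.~Bodlaender, M.~Cygan, S.~Kratsch, and J.~Nederlof. Deterministic single exponential time algorithms for connectivity problems parameterized by treewidth. \emph{Information and Computation}, 243, 2015.

\bibitem{BNS} N.~Buchbinder, J.~Naor, and R.~Schwartz. Simplex partitioning via exponential clocks and the multiway-cut problem. \emph{SIAM Journal on Computing}, 47, 2018.

\bibitem{BGRS} J.~Byrka, F.~Grandoni, T.~Rothvo\ss, and L.~Sanit\`a. Steiner tree approximation via iterative randomized rounding. \emph{Journal of the ACM}, 60, 2013.

\bibitem{Chr} N.~Christofides. Worst-case analysis of a new heuristic for the travelling salesman problem. Technical Report 388, Carnegie-Mellon University, 1976.

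\bibitem{EJ} J.~Edmonds and E.~L.~Johnson. Matching, Euler tours and the Chinese postman. \emph{Mathematical Programming}, 5, 1973.

\bibitem{ET} S.~Even and R.~E.~Tarjan. Computing an $st$-numbering. \emph{Theoretical Computer Science}, 2, 1976.

\bibitem{GGN} J.~Gao, L.~J.~Guibas, and A.~Nguyen. Deformable spanners and applications. \emph{Computational Geometry}, 35, 2006.

\bibitem{GLS} M.~Gr\"otschel, L.~Lov\'asz, and A.~Schrijver. \emph{Geometric Algorithms and Combinatorial Optimization}. Springer, 1988.

\bibitem{GST} S.~Gupta, M.~Sohrabi, and L.~Tun\c{c}el. Approximating graphic TSP by $b$-matchings. arXiv:2611.13585, 2026.

\bibitem{GKL} L.~Gurvits, N.~Klein, and J.~Leake. From trees to polynomials and back again: new capacity bounds with applications to TSP. In \emph{ICALP}, 2024.

\bibitem{KKO} A.~R.~Karlin, N.~Klein, and S.~Oveis Gharan. A (slightly) improved approximation algorithm for metric TSP. In \emph{STOC}, 2021.

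\bibitem{KLS} M.~Karpinski, M.~Lampis, and R.~Schmied. New inapproximability bounds for TSP. \emph{Journal of Computer and System Sciences}, 81, 2015.

\bibitem{MS} T.~M\"omke and O.~Svensson. Approximating graphic TSP by matchings. In \emph{FOCS}, 2011. arXiv:1104.3090.

\bibitem{Muc} M.~Mucha. $13/9$-approximation for graphic TSP. \emph{Theory of Computing Systems}, 55, 2014.

\bibitem{OSS} S.~Oveis Gharan, A.~Saberi, and M.~Singh. A randomized rounding approach to the traveling salesman problem. In \emph{FOCS}, 2011.

\bibitem{RS} N.~Robertson and P.~D.~Seymour. Graph minors. XIII. The disjoint paths problem. \emph{Journal of Combinatorial Theory, Series B}, 63, 1995.

\bibitem{Sch} A.~Schrijver. \emph{Combinatorial Optimization}. Springer, 2003.

\bibitem{SvZ} A.~Seb\H{o} and A.~van Zuylen. The salesman's improved paths through forests. \emph{Journal of the ACM}, 66, 2019.

\bibitem{SV} A.~Seb\H{o} and J.~Vygen. Shorter tours by nicer ears. \emph{Combinatorica}, 34, 2014.

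\bibitem{Ser} A.~I.~Serdyukov. On some extremal walks in graphs (in Russian). \emph{Upravlyaemye Sistemy}, 17, 1978.

\bibitem{TVZ} V.~Traub, J.~Vygen, and R.~Zenklusen. Reducing path TSP to TSP. \emph{SIAM Journal on Computing}, 51, 2022.

\bibitem{Wol} L.~A.~Wolsey. Heuristic analysis, linear programming and branch and bound. \emph{Mathematical Programming Study}, 13, 1980.

\bibitem{Zen} R.~Zenklusen. A 1.5-approximation for path TSP. In \emph{SODA}, 2019.

\end{thebibliography}
\end{document}
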